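\documentclass[a4paper,12pt]{article}

\usepackage{amsmath,amssymb,amsthm}
\usepackage[T1]{fontenc}
\usepackage{geometry}
\usepackage{hyperref}

\title{Divisor classes on generalised theta divisors\\ and generic injectivity of the theta map}
\author{Claude}
\date{Autonomous unpublished manuscript}

\newcommand{\C}{\mathbb{C}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\Kc}{K_C}
\newcommand{\hJ}{\widehat{J}}
\newcommand{\SU}{\mathit{SU}}
\DeclareMathOperator{\Pic}{Pic}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Ker}{Ker}
\DeclareMathOperator{\Coker}{Coker}
\DeclareMathOperator{\Image}{Im}
\DeclareMathOperator{\ch}{ch}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
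\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}

\begin{document}

\maketitle

\begin{abstract}
Let $C$ be a curve of genus $g \ge 4$ and $V$ a general bundle of rank $r$ and trivial determinant over $C$. We deduce from the Lefschetz theorem that the divisor class group of the theta divisor $\Theta_V$, modulo classes coming from the Jacobian, is generated by the Fourier--Mukai transform of $V$. This gives a short proof of Hitching and Hoff's theorem that the theta map $\SU_C(r) \dashrightarrow |r\Theta|$ is generically injective for Petri general curves of genus $g \ge (2r+2)(2r+1)$. The proof applies in every rank to every nonhyperelliptic curve of genus at least $4$.
\end{abstract}

\section{Introduction}

Let $C$ be a nonhyperelliptic curve of genus $g$, with Riemann theta divisor $\Theta \subset \Pic^{g-1}(C)$. Modulo restrictions from $\Pic^{g-1}(C)$, the line bundles on the smooth locus of $\Theta$ form an infinite cyclic group. Beilinson and Polishchuk \cite{BP} proved Torelli's theorem by observing that the Fourier--Mukai transform of a suitable generator is a line bundle supported on a copy of $C$. The purpose of this article is to use the same idea to recover a vector bundle from its theta divisor.

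Denote by $\SU_C(r)$ the moduli space of semistable bundles on $C$ with rank $r$ and trivial determinant. For general $V \in \SU_C(r)$, the locus
\[ \left\{ M \in \Pic^{g-1}(C) : h^0(C, V \otimes M) \ge 1 \right\} , \]
with its determinantal scheme structure, is a divisor $\Theta_V \in |r\Theta|$. The resulting rational map
\begin{equation} \label{thetamap}
\cD \colon \SU_C(r) \ \dashrightarrow \ |r\Theta|
\end{equation}
is the \textsl{theta map}. Beauville \cite[Speculation 6.1]{B06} suggested that for $g \ge 3$ it should be generically injective unless $C$ is hyperelliptic, in which case it should have degree two onto its image.

In rank two this is known, and $\cD$ is even an embedding when $C$ is nonhyperelliptic; see Beauville \cite{B88}, Brivio and Verra \cite{BV96} and van Geemen and Izadi \cite{vGI}. In higher rank, Brivio and Verra \cite{BV12} used Pl\"ucker forms to prove generic injectivity for a general curve whose genus exceeds a bound exponential in $r$. Hitching and Hoff \cite[Theorem 1.1]{HH} then proved it for Petri general curves of genus $g \ge (2r+2)(2r+1)$. Such curves are nonhyperelliptic, so their theorem is contained in the following.

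\begin{theorem} \label{main}
Let $C$ be a nonhyperelliptic curve of genus $g \ge 4$. Then the theta map \eqref{thetamap} is generically injective for every $r \ge 2$.
\end{theorem}

In \cite{HH}, the bundle is read off from the tangent cone to $\Theta_V$ at a point of multiplicity $r+1$, with the help of a theorem of Frobenius on determinants. Most of the work lies in producing a suitable point, by means of Brill--Noether theory, extensions and moduli of coherent systems, and this is the source of the hypotheses on $C$. The proof below does not need any singular point to exist. We observe instead that $\Theta_V$ has a desingularisation which is a complete intersection of ample divisors in a projective bundle over the Jacobian. The Lefschetz theorem then leaves only two candidates, up to twist, for the Fourier--Mukai transform of a second general bundle with the same theta divisor. One of them gives back $V$, and the other forces $C$ to be hyperelliptic.

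The outline of \S\ref{reconstruction} is that of \cite{BP}, where the rank one analogues of Proposition \ref{classgroup} and Lemma \ref{sheaves} are proved using symmetric products of $C$. The desingularisation is modelled on Kempf \cite{K73}. The ampleness we need goes back to Fulton and Lazarsfeld \cite{FL} (see also \cite[\S 2]{L84}), and Debarre \cite{D} has used Lefschetz theorems to compute Picard groups of degeneracy loci. Our contribution is to carry out this programme for generalised theta divisors and apply it to $\cD$. No result of \cite{BP}, \cite{BV12} or \cite{HH} is used. Apart from textbook material, we rely on the Lefschetz theorem and on Mukai's inversion theorem, both stated below.

The article is organised as follows. In \S\ref{singularities} we isolate the one genericity condition that is needed, and desingularise the theta divisor. In \S\ref{reconstruction} we compute the divisor classes and recover the bundle. Theorem \ref{main} is deduced in \S\ref{injectivity}, where we also discuss hyperelliptic curves. The ground field is $\C$, and $C$ is always a smooth connected projective curve of genus $g \ge 4$.

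\section{Desingularisation of theta divisors of vector bundles} \label{singularities}

\subsection{Nondegenerate bundles}

Put $J := \Pic^0(C)$. Let $E \to C$ be a vector bundle of rank $r$ and slope $g-1$. For each $M \in J$, contraction defines the \textsl{Petri trace map}
\[ \bar{\mu} \colon H^0(C, E \otimes M) \otimes H^0(C, \Kc \otimes E^* \otimes M^{-1}) \ \to \ H^0(C, \Kc) . \]
The two factors on the left have the same dimension, as $\chi(C, E \otimes M) = 0$.

\begin{definition}
We call $E$ \textsl{nondegenerate} if, for every $M \in J$, we have $\bar{\mu}(s \otimes t) \ne 0$ whenever $s \ne 0$ and $t \ne 0$.
\end{definition}

The next lemma is a consequence of Laumon's theorem \cite{Lau} that a general bundle is very stable. We give a direct proof.

\begin{lemma} \label{general}
Fix $M_0 \in \Pic^{g-1}(C)$. For all $V$ in a dense open subset of $\SU_C(r)$, the bundle $V \otimes M_0$ is nondegenerate.
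\end{lemma}

\begin{proof}
Take a variety $S$, \'etale over $\SU_C(r)$, carrying a universal family of stable bundles. The pairs $(V, N)$ with $V$ in this family and $N \subset V$ a line subbundle of degree between $1-g$ and $0$ form a scheme $R$ of finite type over $S$. By generic smoothness \cite[Proposition III.10.6]{Har}, for general $V$ the differential of $R \to S$ is surjective at every point $(V, N)$. Thus $N$ extends along each first order deformation of $V$ with trivial determinant. This means that the map
\[ H^1(C, \End_0 V) \ \to \ H^1(C, \Hom(N, V/N)) \]
is zero, where $\End_0$ denotes traceless endomorphisms. But this map is induced by a surjection of bundles on a curve, so it is onto. Its target therefore vanishes, and by Serre duality there is no nonzero map $V/N \to \Kc \otimes N$.

Now let $L = M_0 \otimes M$, and regard nonzero sections $s$ and $t$ as maps $s \colon L^{-1} \to V$ and $t \colon V \to \Kc \otimes L^{-1}$. Let $N$ be the line subbundle generated by $s$; then $1-g \le \deg N \le 0$. If $\bar{\mu}(s \otimes t) = t \circ s$ were zero, then $t$ would vanish on $N$, and $s \circ t$ would give a nonzero map $V/N \to \Kc \otimes N$.
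\end{proof}

\subsection{The desingularisation}

We recall the determinantal construction of the theta divisor. Let $p$ and $q$ be the projections of $C \times J$ to $C$ and $J$. Let $\cP$ be a Poincar\'e bundle on $C \times J$ which is trivial along $\{x_0\} \times J$ for some $x_0 \in C$. Then $\cP_x := \cP|_{\{x\} \times J}$ lies in $\Pic^0(J)$ for all $x \in C$. Choose a reduced divisor $D$ on $C$ of large degree, and consider the restriction map
\[ \gamma \colon \ A := q_* \left( p^* E(D) \otimes \cP \right) \ \longrightarrow \ B := \bigoplus_{x \in D} E(D)|_x \otimes \cP_x . \]
Both $A$ and $B$ are vector bundles of rank $n := r \deg D$. The complex $A \to B$ represents $Rq_*(p^*E \otimes \cP)$, and the kernel and cokernel of $\gamma$ at $M$ are $H^0(C, E \otimes M)$ and $H^1(C, E \otimes M)$. By definition, $\Theta_E \subseteq J$ is the zero scheme of $\det \gamma$.

For $k \ge 1$, let $Z_k$ be the locally closed set $\{ M \in J : h^0(C, E \otimes M) = k \}$. Near a point $M \in Z_k$, we can choose frames in which
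\begin{equation} \label{localform}
\gamma \ = \ \begin{pmatrix} \Gamma & 0 \\ 0 & I_{n-k} \end{pmatrix} ,
\end{equation}
where $\Gamma$ is a $k \times k$ matrix of functions vanishing at $M$. The derivative of $\Gamma$ along $v \in T_M J = H^1(C, \cO_C)$ is, up to sign, the cup product with $v$ (see \cite[Chapter IV]{ACGH} or \cite{CT}). By Serre duality, this says that
\begin{equation} \label{derivative}
d\Gamma_{ij}|_M \ = \ \bar{\mu}(s_j \otimes t_i) \ \in \ H^0(C, \Kc) = T_M^* J
\end{equation}
for suitable bases $(s_j)$ of $H^0(C, E \otimes M)$ and $(t_i)$ of $H^0(C, \Kc \otimes E^* \otimes M^{-1})$.

Let $\pi \colon X \to J$ be the projective bundle of lines in $A$, so $\dim X = g + n - 1$. The composition $\cO_X(-1) \to \pi^* A \to \pi^* B$ is a section of the rank $n$ bundle
\begin{equation} \label{split}
\cO_X(1) \otimes \pi^* B \ \cong \ \bigoplus_{x \in D} \left( \cO_X(1) \otimes \pi^* \cP_x \right)^{\oplus r} .
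\end{equation}
Write $Q \subset X$ for its zero scheme and $\rho \colon Q \to \Theta_E$ for the projection. The fibre of $\rho$ over $M$ is $\PP H^0(C, E \otimes M)$.

\begin{proposition} \label{resolution}
Suppose $E$ is nondegenerate.
\begin{enumerate}
\item[(1)] The scheme $Q$ is smooth of dimension $g-1$ at each of its points.
\item[(2)] We have $\dim Z_k \le g - 2k + 1$. In particular, $\Theta_E$ is a divisor.
\item[(3)] The smooth locus $U$ of $\Theta_E$ is $Z_1$, and $\rho$ is an isomorphism over $U$.
\end{enumerate}
\end{proposition}

\begin{proof}
We work near a point $M \in Z_k$, using \eqref{localform} and \eqref{derivative}.

(1) Locally over $J$, the scheme $Q$ is defined in $J \times \PP^{k-1}$ by the $k$ equations $\Gamma s = 0$. Their differentials at $(M, [s])$ are the forms $\bar{\mu}(s \otimes t_i)$. These are independent, since $t \mapsto \bar{\mu}(s \otimes t)$ is injective.

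(2) The set $Z_k$ is defined by the entries of $\Gamma$, whose differentials at $M$ span $\Image \bar{\mu}$. By nondegeneracy, the linear space $\PP(\Ker \bar{\mu})$ misses the Segre variety $\PP^{k-1} \times \PP^{k-1}$. Its codimension, which is $\dim \Image \bar{\mu}$, is therefore at least $2k-1$.

(3) If $k \ge 2$ then $\det \Gamma$ vanishes to order at least two at $M$. If $k = 1$, then $Q$ and $\Theta_E$ are both given by the single equation $\Gamma = 0$, so $\Theta_E$ is smooth at $M$ by (1).
\end{proof}

From now on we regard $U$ as an open subset of $Q$ as well as of $\Theta_E$.

\section{Reconstruction of bundles from divisor classes on theta divisors} \label{reconstruction}

In this section $E$ is a nondegenerate bundle. Writing $j \colon U \to J$ for the inclusion, we consider the group
\[ G \ := \ \Pic(U) / j^* \Pic(J) . \]
It depends only on the divisor $\Theta_E \subset J$. We will see that $E$ provides it with a generator, and that this generator remembers $E$.

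\subsection{Divisor classes}

We use the Lefschetz theorem in the following form. It is the split case of a theorem of Sommese; see \cite[Theorem 7.1.1]{L04}.

\begin{theorem} \label{lefschetz}
Let $Y$ be a smooth projective variety, and $Z \subset Y$ the zero locus of a section of a direct sum of $n$ ample line bundles. Then $H^i(Y, \Z) \to H^i(Z, \Z)$ is bijective for $i < \dim Y - n$.
\end{theorem}

\noindent (The usual proof for one divisor applies: $Y \setminus Z$ is a union of $n$ smooth affine open sets, so it has no homology in degrees $\ge \dim Y + n$, and one concludes by duality.)

\begin{lemma} \label{ample}
For each $x \in C$, the line bundle $\cO_X(1) \otimes \pi^* \cP_x$ is ample.
\end{lemma}

\begin{proof}
All these line bundles are numerically equivalent to $\cO_X(1)$. A point of $X$ is a pair $(M, [s])$ with $s \colon M^{-1} \to E(D)$ nonzero, and is determined by the subsheaf $\Image s$. For $x \in C$ and $\lambda \in E(D)^*|_x$, the expression $\lambda(s(x))$ defines a section of $\cO_X(1) \otimes \pi^* \cP_x$.

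Let $Y \subseteq X$ be an irreducible closed subvariety of positive dimension. We claim that one of these sections has a zero on $Y$ without vanishing identically on $Y$. If not, then for every $x$ the image of $s(x)$ in $E(D)|_x$ is the same for all $(M, [s]) \in Y$. So all these maps $s$ generate the same line subbundle $N$ and have the same finite set of zeros $T$. Then $\Image s = N(-F)$, where $F$ is an effective divisor of degree $\deg N$ supported on $T$. As there are only finitely many such $F$, this contradicts $\dim Y > 0$.

By the claim, $c_1(\cO_X(1)) \cdot Y$ is numerically equivalent to a nonzero effective cycle. By induction on $\dim Y$ we obtain $c_1(\cO_X(1))^{\dim Y} \cdot Y > 0$, and the Nakai--Moishezon criterion applies.
\end{proof}

\begin{proposition} \label{classgroup}
The group $G$ is generated by the class $\xi$ of $\cO_X(1)|_U$, and is isomorphic to $\Z$ or to $\Z/2\Z$. In particular, its only generators are $\pm \xi$.
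\end{proposition}

\begin{proof}
By \eqref{split} and Lemma \ref{ample}, we may apply Theorem \ref{lefschetz} to $Q \subset X$. Since $\dim X - n = g - 1 \ge 3$, restriction $H^i(X, \Z) \to H^i(Q, \Z)$ is bijective for $i \le 2$. In particular $Q$ is nonempty and connected. As $Q$ is smooth, the Hodge decomposition shows that $H^i(X, \cO_X) \to H^i(Q, \cO_Q)$ is also bijective for $i \le 2$. The exponential sequence now gives
\[ \Pic(Q) \ \cong \ \Pic(X) \ = \ \pi^* \Pic(J) \oplus \Z \cdot \cO_X(1) . \]
Hence $G$ is the quotient of $\Pic(Q)/\Pic(J) \cong \Z$ by the classes of the prime divisors $\Delta \subseteq Q \setminus U$. It suffices to show that each such $\Delta$, if there are any, has class $-2$.

By Proposition \ref{resolution} (2) we have $\dim \rho^{-1}(Z_k) \le g - k$. As $\dim \Delta = g-2$, the divisor $\Delta$ is the closure of a component of $\rho^{-1}(Z_2)$. So a dense open subset of $\Delta$ is a $\PP^1$-bundle over a smooth variety. A fibre $\ell$ of this bundle is a line in a fibre $\PP^{n-1}$ of $\pi$, and the class of $\Delta$ in $\Z$ is therefore $\Delta \cdot \ell$. Adjunction for $Q \subset X$ gives $K_Q \cdot \ell = -n + n = 0$. Adjunction for $\Delta \subset Q$ then gives $\Delta \cdot \ell = K_\Delta \cdot \ell = -2$.
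\end{proof}

\subsection{Reconstruction of the bundle}

The generators of $G$ come from $\gamma$ and its transpose $\gamma^t \colon B^* \to A^*$. Set
\[ E^+ := E, \qquad E^- := \Kc \otimes E^*, \qquad \cF_E^+ := \Coker \gamma, \qquad \cF_E^- := \Coker \gamma^t . \]
Since $\det \gamma \ne 0$, both $\gamma$ and $\gamma^t$ are injective maps of sheaves. Therefore
\begin{equation} \label{directimage}
Rq_* \left( p^* E^{\pm} \otimes \cP^{\pm 1} \right) \ \cong \ \cF_E^{\pm}[-1] ,
\end{equation}
where for the lower sign we use relative Serre duality. Let $\theta \in H^2(J, \Z)$ be the principal polarisation. By Grothendieck--Riemann--Roch (compare \cite[Chapter VIII.2]{ACGH}), the left hand side has Chern character $\chi(C, E^\pm) - r\theta = -r\theta$. Thus
\begin{equation} \label{chern}
\ch ( \cF_E^{\pm} ) \ = \ r\theta .
\end{equation}

\begin{lemma} \label{sheaves}
We have $\cF_E^{\pm} \cong j_* L_E^{\pm}$, where $L_E^{\pm}$ is a line bundle on $U$ whose class in $G$ is $\mp \xi$.
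\end{lemma}

\begin{proof}
Let $\Sigma := \Theta_E \setminus U$. By \eqref{localform} with $k = 1$, the restriction of $\cF_E^{\pm}$ to $J \setminus \Sigma$ is the direct image of a line bundle $L_E^{\pm}$ on $U$, and there is an exact sequence of vector bundles
\[ 0 \to \cO_X(-1)|_U \to A|_U \to B|_U \to L_E^+ \to 0 . \]
Taking determinants shows that $L_E^+$ has class $-\xi$, and dualising shows that $L_E^- \cong \cO_X(1)|_U$.

By Proposition \ref{resolution}, the set $\Sigma$ has codimension at least three in $J$. So the local cohomology sheaves $\mathcal{H}^i_\Sigma$ of a vector bundle on $J$ vanish for $i \le 2$. As $\cF_E^{\pm}$ is the cokernel of an injection of locally free sheaves, $\mathcal{H}^i_\Sigma(\cF_E^{\pm}) = 0$ for $i \le 1$. In other words, $\cF_E^{\pm}$ is the direct image of its restriction to $J \setminus \Sigma$.
\end{proof}

Write $\hJ := \Pic^0(J)$. Mukai's inversion theorem \cite[Theorem 2.2]{Muk} states that the integral functor $\Phi \colon D^b(\hJ) \to D^b(J)$, whose kernel is the normalised Poincar\'e bundle on $\hJ \times J$, is an equivalence. By the autoduality of the Jacobian, the map
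\[ a \colon C \to \hJ, \qquad x \mapsto \cP_x \]
is an Abel--Jacobi embedding. In particular, $a^*$ identifies the holomorphic $1$-forms on $\hJ$ with $H^0(C, \Kc)$.

\begin{theorem} \label{recovery}
Let $E$ and $E'$ be nondegenerate bundles of rank $r$ and slope $g-1$ with $\Theta_E = \Theta_{E'}$. Then either $E' \cong E$, or $C$ has a hyperelliptic involution $\iota$ and $E' \cong \iota^*(\Kc \otimes E^*)$.
\end{theorem}

\begin{proof}
The two bundles have the same $U$ and the same $G$. By Proposition \ref{classgroup} and Lemma \ref{sheaves}, the class of $L_{E'}^+$ generates $G$, and every generator of $G$ is the class of $L_E^+$ or $L_E^-$. Hence $L_{E'}^+ \cong L_E^{\varepsilon} \otimes j^* \alpha$ for some sign $\varepsilon$ and some $\alpha \in \Pic(J)$. Applying $j_*$, we obtain
\begin{equation} \label{twist}
\cF_{E'}^+ \ \cong \ \cF_E^{\varepsilon} \otimes \alpha .
\end{equation}
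By \eqref{chern}, this gives $r\theta = r\theta \cdot e^{c_1(\alpha)}$, so $\theta \cdot c_1(\alpha) = 0$. Multiplication by $\theta$ is injective on $H^2(J, \Q)$ for $g \ge 3$, by the hard Lefschetz theorem. As $H^2(J, \Z)$ is torsion free, $\alpha$ belongs to $\hJ$.

Consider the embedding $b := \varepsilon a + \alpha \colon C \to \hJ$. The normalised Poincar\'e bundle pulls back under $b \times \mathrm{id}_J$ to $\cP^{\varepsilon} \otimes q^* \alpha$. Hence, by \eqref{directimage} and \eqref{twist},
\[ \Phi(a_* E') \ \cong \ \cF_{E'}^+[-1] \ \cong \ (\cF_E^{\varepsilon} \otimes \alpha)[-1] \ \cong \ \Phi(b_* E^{\varepsilon}) . \]
Mukai's theorem yields $a_* E' \cong b_* E^{\varepsilon}$. Comparing supports, we find an automorphism $\sigma$ of $C$ with $b = a \circ \sigma$, and then $E' \cong \sigma_* E^{\varepsilon}$.

Pulling back $1$-forms by $a \circ \sigma = \varepsilon a + \alpha$ shows that $\sigma$ acts on $H^0(C, \Kc)$ as the scalar $\varepsilon$. So $\sigma$ preserves each fibre of the canonical map. Therefore either $\sigma$ is the identity and $\varepsilon = +1$, or $\sigma$ is a hyperelliptic involution and $\varepsilon = -1$.
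\end{proof}

\section{Generic injectivity of the theta map} \label{injectivity}

\begin{proof}[Proof of Theorem \ref{main}]
Fix $M_0 \in \Pic^{g-1}(C)$, and let $V$ and $V'$ belong to the dense open set of Lemma \ref{general}. Then $E := V \otimes M_0$ and $E' := V' \otimes M_0$ are nondegenerate, and $\Theta_V$ and $\Theta_{V'}$ are the translates by $M_0$ of the divisors $\Theta_E$ and $\Theta_{E'}$. Suppose $\Theta_V = \Theta_{V'}$. As $C$ is nonhyperelliptic, Theorem \ref{recovery} gives $E' \cong E$, and so $V' \cong V$.
\end{proof}

\begin{remark}
Suppose $C$ is hyperelliptic. Then $M_0 \otimes \iota^* M_0 \cong \Kc$, so the same argument gives $V' \cong V$ or $V' \cong \iota^* V^*$. As noted in \cite[\S 6]{B06}, the involution $V \mapsto \iota^* V^*$ of $\SU_C(r)$ is nontrivial and $\cD$ is invariant under it. Hence $\cD$ has degree two onto its image. Both parts of Beauville's speculation therefore hold for all $g \ge 4$.
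\end{remark}

\begin{remark}
The argument does not cover genus three. There $Q$ is a surface, and the Lefschetz theorem no longer shows that $\Pic(X) \to \Pic(Q)$ is surjective.
\end{remark}

\end{document}
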